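# First-order definability of regular tree languages is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether a regular language of finite trees is definable in first-order logic with the descendant order. This answers a question raised by Thomas in 1984. The result holds already for unlabelled binary trees. The same reduction gives undecidability for every logic between CTL and chain logic with modular counting. It also shows that it is undecidable whether a modal μ-calculus formula is expressible in CTL, or in CTL\*.

## 1. Introduction

Unless stated otherwise, trees are finite, ranked and ordered. First-order logic (FO) uses the labels, the descendant order and the $i$-th child relations. Chain logic (CL) adds quantification over sets of nodes that are totally ordered by descendance. The suffix +MOD adds the quantifiers "the number of $x$ satisfying $\theta$ is $r$ modulo $p$". The temporal logic CTL, recalled in Section 2, is contained in FO.

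**Previous results.** For words, FO-definability is decidable by the theorems of Schützenberger and McNaughton–Papert. Thomas [17] asked whether the same holds for trees. The following was known.

- Aperiodicity, the criterion for words, does not suffice for trees (Heuter [11], Potthoff [16]).
- There are exact but non-effective algebraic characterizations, due to Ésik and Weil [10], Bojańczyk [3], and Bojańczyk, Straubing and Walukiewicz [8]. The last paper also leaves the problem open for CTL, CTL\* and PDL.
- Definability is decidable for FO without the descendant order (Benedikt and Segoufin [1]), for some fragments of low quantifier alternation [6, 7], and for two-variable logic (Place and Segoufin [14]).
- Blumensath [2] gave decidable necessary conditions and decidable sufficient conditions.
- Separability of *two* regular tree languages by a deterministic tree-walking automaton is undecidable (Bojańczyk [4], building on work of Kopczyński).

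Bojańczyk and Michalewski [5] conjectured that definability in chain logic is decidable. Thomas's question is still recorded as open in 2026 [18].

**New results.**

**Theorem 1.** There are a fixed ranked alphabet $\Gamma$ and an algorithm that, given a Turing machine $M$, computes an automaton for a regular language $L_M$ of $\Gamma$-trees such that:

1. if $M$ halts on the empty input, then $L_M$ is definable in CTL, and hence in FO;
2. otherwise, $L_M$ is not definable in CL+MOD.

So definability is undecidable for every logic between CTL and CL+MOD. This answers Thomas's question and refutes the conjecture on chain logic.

**Corollary 2.**

(a) Definability of regular tree languages in each of FO, FO+MOD and CL is $\Sigma^0_1$-complete. This holds over every fixed alphabet with a constant and a letter of rank at least 2.

(b) It is undecidable whether the preclone of a given tree automaton belongs to the least pseudovariety that contains $T_\exists$ and is closed under block product, in the sense of [10].

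(c) For regular languages of finite unranked trees, definability is undecidable in each of CTL, CTL\*, PDL, and FO with the descendant order (with or without sibling order).

(d) It is undecidable whether a modal μ-calculus formula is equivalent, over Kripke structures, to a CTL formula. The same holds for CTL\*.

**Method.** We compress separation problems. Suppose two languages are given by an automaton whose states are $d$-bit vectors and whose transitions are specified by $s$ clauses. We write the run into the tree, encrypting each bit by a subtree of the same kind. A formula separating the two languages serves as a decryption key. Without such a formula, the bits stay hidden (Section 3).

Each clause can be checked by a small automaton. This gives $2s$ languages, which a second construction turns into two (Section 4). The new pair has an explicit automaton of size polynomial in $d+s$. It is separable if the old pair is, but any lower bound on the depth of a separator grows by one. We then apply this compression to its own description (Section 5).

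The last step is the recursive compression method, used for tilings by Durand, Romashchenko and Shen [9] and in the proof of MIP\* = RE [12]; see also [13]. Separation of more than two languages is a form of the covering problem [15]. Hiding bits in Boolean expressions is inspired by the undefinability of Boolean evaluation, due to Potthoff for FO and Bojańczyk for CL (see [5]).

## 2. Separable families and confused families

### 2.1 Multitrees, formulas and grammars

To treat unranked trees at the same time, we allow several children in each direction. A *multitree* over a ranked alphabet is a finite unordered labelled tree whose edges have *directions*. The edges leaving a node of rank $r$ have directions in $\{1,\dots,r\}$, and each of these occurs at least once. A *tree* is a multitree in which each occurs exactly once. A reader interested only in Theorem 1 may read "multitree" as "tree" throughout. All our constructions use ranks at most 2.

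*CTL formulas* are built from letters, Boolean connectives and two modalities:

- $\langle i\rangle\varphi$: some child in direction $i$ (an *$i$-child*) satisfies $\varphi$;
- $\mathsf{EU}(\varphi,\psi)$: some downward path from the current node, possibly of length 0, has $\psi$ at its last node and $\varphi$ at all earlier nodes.

We write $\mathsf{EX}\varphi$ for $\bigvee_i\langle i\rangle\varphi$ and $\mathsf{EF}\varphi$ for $\mathsf{EU}(\mathrm{true},\varphi)$. A multitree satisfies a formula if its root does.

A *grammar* is a finite set of rules $A\to a(B_1,\dots,B_r)$, where $a$ has rank $r$. A *derivation* assigns a nonterminal to each node of a multitree. For each node labelled $a$ that carries $A$, there must be a rule $A\to a(B_1,\dots,B_r)$ such that all its $i$-children carry $B_i$. We write $L(A)$ for the set of multitrees having a derivation with $A$ at the root.

**Definition.** A family $(L_1,\dots,L_m)$ of sets of multitrees is *separable* if there are CTL formulas $\varepsilon_1,\dots,\varepsilon_m$ such that, for each $i$, every member of $L_i$ satisfies some $\varepsilon_j$ but does not satisfy $\varepsilon_i$.

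Thus $\varepsilon_i$ certifies that the input is not in $L_i$. A pair is separable exactly when some CTL formula is true on one set and false on the other. Separability is preserved when the sets shrink.

### 2.2 Cascades

Lower bounds use a variant of the wreath product descriptions of tree logics in [3, 5, 8].

A *cascade of depth $k$* is a sequence of maps $h_1,\dots,h_k$ from trees to finite commutative monoids $N_1,\dots,N_k$, subject to the following condition. Write $t\sim_j t'$ if $h_i(t)=h_i(t')$ for all $i\le j$, so that $\sim_0$ relates all trees. We require
$$h_j(a(t_1,\dots,t_r))=c+\sum_{i=1}^r f_i(h_j(t_i)),$$
where $c\in N_j$ and the endomorphisms $f_i$ of $N_j$ depend only on $j$, on $a$, and on the $\sim_{j-1}$-classes of $t_1,\dots,t_r$.

A *context* is a tree with holes at some leaves. Each hole is filled separately.

**Lemma 3.** Fix a cascade.

(a) Each $\sim_j$ is a congruence.

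(b) Let $\eta$ be a map on trees that replaces each letter of rank $r$ by a fixed context with $r$ holes, one for each child. Then $h_1\eta,\dots,h_j\eta$ is a cascade.

(c) For each $j\ge1$ there is a number $\nu_j$ with the following property. For every context and every $\sim_{j-1}$-class, the holes can be coloured with $\nu_j$ colours so that, if they are filled with trees from that class, permuting these trees among holes of equal colour preserves the $\sim_j$-class of the result.

*Proof.* We claim that for every context $C$,
$$h_j(C[t_1,\dots,t_n])=c+\sum_p f_p(h_j(t_p)),$$
where $c$ and the endomorphisms $f_p$ depend only on $j$, $C$ and the $\sim_{j-1}$-classes of the $t_p$.

Use induction on $j$. Since $\sim_{j-1}$ is a congruence, these classes determine the $\sim_{j-1}$-class at every node of $C$, and hence the coefficients used there. Composing the defining equations gives the claim, which implies (a) for $j$. Part (b) follows from the claim. For (c), colour hole $p$ by $f_p$, and let $\nu_j$ be the number of endomorphisms of $N_j$. ∎

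**Lemma 4.** For every CL+MOD sentence there is a cascade, of some depth $k$, such that $\sim_k$-equivalent trees agree on the sentence.

*Proof.* Represent values of free variables by marks on nodes. A marking is *legal* if each node variable marks one node and each chain variable marks a chain. We show by induction that every formula has a deterministic bottom-up automaton such that:

- on legally marked trees, it evaluates the formula correctly;
- on unmarked trees, its state is determined by the values of some cascade.

Restricting attention to unmarked trees in this way follows [10].

For an atomic formula, the automaton records which node variables mark the root, which occur anywhere, and whether the atom has been witnessed. All unmarked trees get the same state. For Boolean connectives, take products of automata and concatenate cascades.

Now quantify a variable $z$ in a formula whose automaton has state set $Q$ and transitions $\delta_a$. For a tree $t$ without the mark $z$, let $q(t)$ be its state. Write $a^z$ for the letter $a$ with the mark $z$ added. For $t=a(t_1,\dots,t_r)$, put $q_i=q(t_i)$.

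*Node quantifiers.* Let $p$ be the modulus, with $p=1$ for $\exists$. Let $\mathbb N_p$ be the quotient of $(\mathbb N,+)$ that identifies positive integers congruent modulo $p$. Let $g(t)\in\mathbb N_p^Q$ count, for each state, the placements of $z$ that yield this state. Then $g(t)$ is the unit vector of $\delta_{a^z}(q_1,\dots,q_r)$ plus $\sum_i f_i(g(t_i))$. Here $f_i$ is the endomorphism induced by $q\mapsto\delta_a(q_1,\dots,q,\dots,q_r)$, with $q$ in place $i$.

*Chain quantifiers.* Let $g(t)\in(2^Q,\cup)$ be the set of states obtained by marking a chain with $z$. A chain meets at most one of the $t_i$. So $g(t)$ is the union of $\{\delta_a(q_1,\dots,q_r),\delta_{a^z}(q_1,\dots,q_r)\}$ and the sets
$$f_i(g(t_i))=\{\delta_{a'}(q_1,\dots,q,\dots,q_r): q\in g(t_i),\ a'\in\{a,a^z\}\}.$$

In both cases $(q(t),g(t))$ is computed by an automaton and determines the truth of the quantified formula. On unmarked trees, the earlier cascade determines the $q_i$, so $g$ can be appended to it. ∎

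**Definition.** A family $(L_1,\dots,L_m)$ is *$k$-confused* if for every cascade of depth $k$ there are trees $t_i\in L_i$ that are pairwise $\sim_k$-equivalent.

The witnesses must be trees, not merely multitrees. A family is 0-confused exactly when each set contains a tree. A $k$-confused family is $j$-confused for $j\le k$, since cascades can be padded with trivial monoids. Both confusion and separability persist if unused letters are added to the alphabet.

## 3. Hiding a run in the tree

### 3.1 Clause systems

Let $\Sigma_\ell$ be the alphabet of pairs $(r,u)$ with $r\in\{0,1,2\}$ and $u\in\{0,1\}^\ell$, where $(r,u)$ has rank $r$.

A *system* $S$ consists of integers $\ell\ge1$ and $d\ge\ell+2$ and a list of $s\ge2$ clauses. Repeated clauses count as separate entries. A *clause* has a rank $r\le2$ and is a disjunction of at most four literals in the variables $x_{i,j}$, where $0\le i\le r$ and $1\le j\le d$.

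Let $\beta$ assign a vector in $\{0,1\}^d$ to each node of a multitree over $\Sigma_\ell$. A clause of rank $r$ *fails* at a node $y_0$ if $y_0$ has rank $r$ and, for some choice of $i$-children $y_i$ ($1\le i\le r$), the assignment $x_{i,j}=\beta(y_i)_j$ falsifies it. We call $\beta$ a *solution* if no clause fails anywhere and $\beta(y)$ begins with $u$ whenever $y$ is labelled $(r,u)$.

Bit $\ell+1$ is called the *flag* and bit $\ell+2$ the *output*. For $b\in\{0,1\}$, let $L_b(S)$ be the set of multitrees having a solution with flag 1 and output $b$ at the root. We call $S$ separable, or $k$-confused, if the pair $(L_0(S),L_1(S))$ is.

### 3.2 Expressions

Fix a system $S$. An *expression* is a multitree derived from $E$ in the following grammar, where $r\in\{0,1,2\}$:
$$
\begin{aligned}
E&\to \mathsf 0\mid \mathsf 1\mid \mathsf{or}(E,E)\mid \mathsf{and}(R,R), & I&\to \mathsf 0\mid \mathsf 1,\\
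R&\to \mathsf{rec}_r(T_1,B_r), & B_r&\to \mathsf{fork}_r(R,\dots,R),\\
T_j&\to \mathsf{cell}(I,T_{j+1})\quad(j\le\ell), & T_j&\to\mathsf{cell}(E,T_{j+1})\quad(\ell<j\le d),\\
T_{d+1}&\to\mathsf{nil}.
\end{aligned}
$$
The letter $\mathsf{fork}_r$ has rank $r$. These twelve letters form the alphabet $\Gamma$, which does not depend on $S$.

The set of expressions is CTL-definable. It is described by a condition on the root label and a condition, imposed at every node, on the labels reached by direction sequences of length at most $d+1$.

A *value node* is a node labelled $\mathsf 0$, $\mathsf 1$, $\mathsf{or}$ or $\mathsf{and}$. A *record* is a node labelled by some $\mathsf{rec}_r$. For a record $x$ we use the following terms.

- Its *$j$-th entries* are the nodes reached by direction 1, then $j-1$ times direction 2, then direction 1. They are value nodes.
- Its *$i$-successors* are the nodes reached by direction 2 and then direction $i$. They are records.
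- Its *skeleton* $\mathrm{sk}(x)$ is the multitree over $\Sigma_\ell$ formed by $x$ and its iterated successors, with $i$-successors as $i$-children. A record labelled $\mathsf{rec}_r$ gets the label $(r,u)$, where $u_j=1$ exactly when some $j$-th entry is labelled $\mathsf 1$.

For a map $V$ from value nodes to $\{0,1\}$, define $\beta^V(x)\in\{0,1\}^d$ by letting its $j$-th bit be the maximum of $V$ over the $j$-th entries of $x$.

We define one such map, $\mathrm{val}$, by induction on height:

- the leaves $\mathsf 0$ and $\mathsf 1$ have values 0 and 1;
- an $\mathsf{or}$-node has the maximum value of its children;
- an $\mathsf{and}$-node has value 1 exactly when it has a *positive* child in each direction, where a record $x$ is positive if $\beta^{\mathrm{val}}(x)$ has output 1.

For a clause $\chi$, a *$\chi$-error for $V$* is either a record $x$ such that $\chi$ fails at the root of $\mathrm{sk}(x)$ under $\beta^V$, or an $\mathsf{and}$-node with a child $x$ such that $\beta^V(x)$ has flag 0. An *error* is a $\chi$-error for some $\chi$. Whether a node is a $\chi$-error depends on $V$ only strictly below that node.

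Let $K_{\chi,b}$ be the set of expressions whose root has $\mathrm{val}=b$ and which have no $\chi$-error for $\mathrm{val}$. Put
$$H_b(S)=\bigcap_\chi K_{\chi,b}.$$
The sets $H_0(S)$ and $H_1(S)$ are disjoint. They are definable in monadic second-order logic, effectively from $S$, because $\mathrm{val}$ is the unique solution of a local recursion.

**Lemma 5.** If $S$ is separable, then $H_1(S)$ is CTL-definable and the family of all $2s$ sets $K_{\chi,b}$ is separable.

*Proof.* Let $\varphi$ be true on $L_1(S)$ and false on $L_0(S)$. Define a map $\mathrm{guess}$ like $\mathrm{val}$, except that a record $x$ is now positive if $\mathrm{sk}(x)\models\varphi$.

*The map $\mathrm{guess}$ is definable.* Translate each formula $\psi$ over $\Sigma_\ell$ into a formula $\psi^*$ that holds at a record $x$ exactly when $\mathrm{sk}(x)\models\psi$. A letter $(r,u)$ is tested using $\mathsf{rec}_r$ and the formulas $\langle1\rangle\langle2\rangle^{j-1}\langle1\rangle\mathsf 1$ for $j\le\ell$. Boolean connectives are kept, and
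$$(\langle i\rangle\psi)^*=\langle2\rangle\langle i\rangle\psi^*,\qquad
\mathsf{EU}(\psi,\theta)^*=\mathsf{EU}\big(\mathsf{fork}\vee(\mathsf{rec}\wedge\psi^*),\ \mathsf{rec}\wedge\theta^*\big).$$
Here $\mathsf{fork}$ and $\mathsf{rec}$ denote the disjunctions over $r$. Then $\mathrm{guess}=1$ is expressed by
$$\mathsf{EU}\big(\mathsf{or},\ \mathsf 1\vee(\mathsf{and}\wedge\langle1\rangle\varphi^*\wedge\langle2\rangle\varphi^*)\big).$$

It follows that each bit of $\beta^{\mathrm{guess}}$ is definable. Failure of a clause is a conjunction of a condition on the record and, for each $i$, the existence of an $i$-successor with prescribed bits. So a CTL formula $\mathrm{err}_\chi$ defines the $\chi$-errors for $\mathrm{guess}$. Put $\mathrm{err}=\bigvee_\chi\mathrm{err}_\chi$.

*Claim.* Suppose that, for one of the maps $\mathrm{val}$ and $\mathrm{guess}$, there is no error at or below a node $y$. Then the two maps agree at and below $y$.

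By induction on height, they agree strictly below $y$. Hence they have the same errors at or below $y$, namely none. The only nontrivial case is that $y$ is an $\mathsf{and}$-node. For each child $x$, the assignment $\beta^{\mathrm{val}}$ is a solution on $\mathrm{sk}(x)$ with flag 1 at the root. If its output there is $b$, then $\mathrm{sk}(x)\in L_b(S)$. So $\mathrm{sk}(x)\models\varphi$ exactly when $b=1$. The two notions of positivity therefore agree at $x$, which proves the claim.

By the claim, $H_1(S)$ is the set of expressions satisfying $\neg\mathsf{EF}\,\mathrm{err}\wedge(\mathrm{guess}=1)$. So it is CTL-definable.

For separability, put
$$\varepsilon_{\chi,b}=\mathsf{EF}(\mathrm{err}_\chi\wedge\neg\mathsf{EX}\,\mathsf{EF}\,\mathrm{err})\ \vee\ (\neg\mathsf{EF}\,\mathrm{err}\wedge \mathrm{guess}\ne b).$$
Every expression satisfies one of these formulas, since it has either no error for $\mathrm{guess}$ or a lowest one.

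Suppose the first disjunct holds, witnessed by $y$. The claim applies to the children of $y$, so $y$ is also a $\chi$-error for $\mathrm{val}$. If the second disjunct holds, the claim gives $\mathrm{val}\ne b$ at the root. In either case the expression is not in $K_{\chi,b}$. ∎

**Lemma 6.** If $S$ is $k$-confused, then $(H_0(S),H_1(S))$ is $(k+1)$-confused.

*Proof.* Fix a cascade of depth $k+1$ over $\Gamma$. For $j=0,\dots,k+1$ we construct trees $e_b\in H_b(S)$ with $e_0\sim_j e_1$. For $j=0$ take the leaves $\mathsf 0$ and $\mathsf 1$. Suppose we have $e_0\sim_j e_1$ with $j\le k$.

For a tree $w$ over $\Sigma_\ell$, let $\eta(w)$ be the tree of records with skeleton $w$ in which all entries after the first $\ell$ are $e_0$. By Lemma 3(b), $h_1\eta,\dots,h_j\eta$ is a cascade. Since $S$ is $j$-confused, there are trees $w_b\in L_b(S)$ with $\eta(w_0)\sim_j\eta(w_1)$.

Choose a solution witnessing $w_b\in L_b(S)$. In $\eta(w_b)$, replace the entry $e_0$ by $e_1$ wherever the corresponding bit of the solution is 1. Call the result $W_b$. By Lemma 3(a),
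$$W_0\sim_j\eta(w_0)\sim_j\eta(w_1)\sim_j W_1.$$
On the skeleton of $W_b$, the assignment $\beta^{\mathrm{val}}$ is the chosen solution. Since $e_0$ and $e_1$ have no errors, $W_b$ has no errors either. Its root has flag 1 and output $b$.

Now take a context that joins $\nu_{j+1}+1$ copies of $\mathsf{and}(\square,\square)$ by $\mathsf{or}$-nodes. Colour its holes by Lemma 3(c), using the $\sim_j$-class of $W_0$. Two of the copies have first holes of the same colour.

Fill one of these two copies with $(W_1,W_1)$ and every other copy with $(W_0,W_0)$. This gives a tree in $H_1(S)$. Exchange the first arguments of the two copies. They become $(W_0,W_1)$ and $(W_1,W_0)$, so we get a tree in $H_0(S)$. The two trees are $\sim_{j+1}$-equivalent. ∎

### 3.3 A small grammar for each clause

An automaton for $H_b(S)$ may need exponentially many states in $d$. A single clause is much cheaper to check.

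Fix a clause $\chi$. Let $J$ consist of the bit positions mentioned in $\chi$, the flag and the output, so $|J|\le6$. Let $\alpha,\alpha',\alpha_i$ range over $\{0,1\}^J$ and $b,c$ over $\{0,1\}$. The grammar for $\chi$ has these rules:

- $E_b\to\mathsf b$ and $I_b\to\mathsf b$, where $\mathsf b$ is the leaf $\mathsf 0$ or $\mathsf 1$ corresponding to $b$;
- $E_{b\vee c}\to\mathsf{or}(E_b,E_c)$;
- $E_{b\wedge c}\to\mathsf{and}(R_\alpha,R_{\alpha'})$, if $\alpha,\alpha'$ have flag 1 and outputs $b,c$;
- $R_\alpha\to\mathsf{rec}_r(T_{\alpha,1},B_{(\alpha_1,\dots,\alpha_r)})$, unless $\chi$ has rank $r$ and is falsified by $(\alpha,\alpha_1,\dots,\alpha_r)$;
- $B_{(\alpha_1,\dots,\alpha_r)}\to\mathsf{fork}_r(R_{\alpha_1},\dots,R_{\alpha_r})$;
- $T_{\alpha,j}\to\mathsf{cell}(I_b,T_{\alpha,j+1})$ for $j\le\ell$, and $T_{\alpha,j}\to\mathsf{cell}(E_b,T_{\alpha,j+1})$ for $\ell<j\le d$, in both cases provided that $j\notin J$ or $b=\alpha_j$;
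- $T_{\alpha,d+1}\to\mathsf{nil}$.

Write $E^\chi_b$ for its nonterminal $E_b$. By induction on height, in any derivation a node carrying $E_b$ or $I_b$ has value $b$, and a record $x$ carrying $R_\alpha$ has $\beta^{\mathrm{val}}(x)|_J=\alpha$. Hence $L(E^\chi_b)\subseteq K_{\chi,b}$. Conversely, every *tree* in $K_{\chi,b}$ has a derivation from $E_b^\chi$, obtained by using its actual values.

Lemmas 5 and 6 now give:

**Lemma 7.** The family of the $2s$ languages $L(E^\chi_b)$ is separable if $S$ is separable. It is $(k+1)$-confused if $S$ is $k$-confused.

## 4. From many languages to two

Take a grammar with distinguished nonterminals $A_1,\dots,A_m$, where $m\ge3$. Let $u,v$ range over $\{1,\dots,m-1\}$. Add fresh constants $\mathsf{leaf}_v$, fresh binary letters $\mathsf{gate}_v$ and $\mathsf{guard}$, and fresh nonterminals with the following rules, for all $u$ and $v$:
$$
\begin{aligned}
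X_v&\to\mathsf{leaf}_v\mid\mathsf{gate}_u(G_v,G_v)\mid\mathsf{gate}_v(G_v,Z)\mid\mathsf{gate}_v(Z,G_v),\\
G_v&\to\mathsf{guard}(A_v,X_v),\\
Z&\to\mathsf{guard}(A_m,\top),\\
\top&\to a(\top,\dots,\top)\quad\text{for every old or new letter }a.
\end{aligned}
$$
Informally, a gate passes the value $v$ to both arguments, except that $\mathsf{gate}_v$ may have junk in one argument. Junk is signalled by a member of $L(A_m)$.

**Lemma 8.** If $(L(A_1),\dots,L(A_m))$ is separable, so is $(L(X_1),\dots,L(X_{m-1}))$. If the first family is $k$-confused, so is the second.

*Proof of separability.* Let $\varepsilon_1,\dots,\varepsilon_m$ separate the first family, and put $\rho_i=\langle1\rangle\varepsilon_i$. In any derivation, a node carrying $G_v$ satisfies some $\rho_i$ but not $\rho_v$. A node carrying $Z$ satisfies some $\rho_i$ but not $\rho_m$. For $i<m$ define
$$
\begin{aligned}
\tau_i&=\bigvee_{u\ne i}\big(\mathsf{leaf}_u\vee(\mathsf{gate}_u\wedge\mathsf{EX}\rho_i)\big)\ \vee\ \big(\mathsf{gate}_i\wedge\langle1\rangle\rho_i\wedge\langle2\rangle\rho_i\big),\\
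\varepsilon'_i&=\mathsf{EU}\Big(\bigvee_u\mathsf{gate}_u\vee(\mathsf{guard}\wedge\rho_m),\ \tau_i\Big).
\end{aligned}
$$
Fix a derivation of a multitree $t$ from $X_v$.

First we show that $t\not\models\varepsilon'_v$. No node carrying $X_v$ satisfies $\tau_v$, as there are three possibilities for such a node:

- it is labelled $\mathsf{leaf}_v$;
- it is labelled $\mathsf{gate}_u$ with $u\ne v$, and all its children carry $G_v$;
- it is labelled $\mathsf{gate}_v$, and all its children in one direction carry $G_v$.

A path witnessing $\varepsilon'_v$ cannot visit a node carrying $Z$ or $A_v$, since such a node satisfies neither argument of $\mathsf{EU}$. It cannot end at a guard. So it would end at a node carrying $X_v$, which is impossible.

Next we show, by induction on height, that $t$ satisfies some $\varepsilon'_i$. The tree $\mathsf{leaf}_v$ satisfies $\tau_i$ for every $i\neq v$, and such an $i<m$ exists because $m\ge3$. Now let the root be labelled $\mathsf{gate}_u$.

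If some child satisfies $\rho_m$, that child carries $G_v$. By induction, a 2-child of it satisfies some $\varepsilon'_i$, and then so does $t$.

Otherwise, choose one child in each direction. They satisfy $\rho_i$ and $\rho_{i'}$ for some $i,i'<m$. If $i\ne u$, the root satisfies $\tau_i$. If $i'\ne u$, it satisfies $\tau_{i'}$. If $i=i'=u$, it satisfies $\tau_u$.

*Proof of confusion.* Fix a cascade of depth $k$, and choose pairwise $\sim_k$-equivalent trees $w_i\in L(A_i)$. For $j=0,\dots,k$ we construct pairwise $\sim_j$-equivalent trees $x_v\in L(X_v)$. For $j=0$ take $x_v=\mathsf{leaf}_v$. Suppose we have them for some $j<k$.

Choose $D$ with $2^D>m\,\nu_{j+1}$. Form a context $C$ from a complete binary tree of gates with $D(m-1)$ levels. For each $u$, exactly $D$ of the levels are labelled $\mathsf{gate}_u$. Each argument of each gate has the form $\mathsf{guard}(w_1,\cdot)$, where the second place holds the next gate or, at the last level, a hole. Colour the holes by Lemma 3(c), using the $\sim_j$-class of the $x_v$.

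For $z\in\{1,2\}^D$, let $\Pi(v,z)$ be the set of holes whose path from the root takes the directions $z$ at the levels labelled $\mathsf{gate}_v$. For fixed $v$, these $2^D$ sets partition the holes. For each colour class $Y$, fewer than $m$ of them contain more than $|Y|/(m-1)$ holes of $Y$. By the choice of $D$, one of them, say $\Pi_v$, satisfies
$$|\Pi_v\cap Y|\le\lfloor |Y|/(m-1)\rfloor\qquad\text{for every colour class }Y.$$

For each $Y$, fix a multiset of $|Y|$ trees among $x_1,\dots,x_{m-1}$ that contains each $x_v$ at least $\lfloor|Y|/(m-1)\rfloor$ times. For each $v$, distribute these multisets over their classes so that every hole of $\Pi_v$ receives $x_v$. By Lemma 3(c), the resulting $m-1$ trees are pairwise $\sim_{j+1}$-equivalent.

In the tree for $v$, consider each guard of $C$. Replace its first argument $w_1$ by $w_v$ if the guard lies above a hole of $\Pi_v$, and by $w_m$ otherwise. This preserves the $\sim_{j+1}$-class, because $j+1\le k$.

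The new tree belongs to $L(X_v)$. Indeed, the paths to $\Pi_v$ continue through both arguments of each $\mathsf{gate}_u$ with $u\ne v$ that they meet, and through exactly one argument of each $\mathsf{gate}_v$. They end in copies of $x_v$. Assign $X_v$ and $G_v$ along these paths, and $Z$ to the guards that branch off them. ∎

### The compressed grammar

Given a system $S$, take the disjoint union of its $s$ clause grammars, with the $2s$ distinguished nonterminals $E_b^\chi$. Apply the construction above for $m=2s,2s-1,\dots,3$, with fresh symbols at each stage. Call the result $\mathcal G(S)$. It has two distinguished nonterminals, its *start symbols*, which we number 0 and 1. Each of them derives a one-node tree. Lemmas 7 and 8 give:

**Proposition 9.** The pair of languages of $\mathcal G(S)$ is always 0-confused. It is separable if $S$ is separable, and it is $(k+1)$-confused if $S$ is $k$-confused.

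We also need two facts that can be read off the rules.

**(E1)** Every letter and nonterminal of $\mathcal G(S)$ has a name of $O(\log(d+s))$ bits. A name consists of a tag of bounded size and at most two integers. In Section 3.3 these are a clause index and a position $j$; in Section 4 they are a stage $m$ and an index $v$.

**(E2)** Given $\ell,d,s$ in binary, one can test whether a candidate rule belongs to $\mathcal G(S)$ in time polynomial in its length and $\log(d+s)$, after looking up at most one clause of $S$ by its index. The test compares tags, performs simple arithmetic on the integers in the names, and possibly evaluates that clause.

## 5. A self-referential sequence of systems

Machines are deterministic, have one two-way infinite tape, and are coded in binary by their full transition tables. A halting configuration repeats forever.

**Proposition 10.** From a machine $M$ one can compute a system $S_M$ that is separable if $M$ halts on the empty input, and is $k$-confused for every $k$ otherwise.

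*Proof.*

**Step 1: a grammar described by a program.** Let $P$ and $M$ be machine codes, let $n\ge|P|+|M|$, and put $\ell=n^2$. Define a grammar $\mathcal R(P,M,n)$ over $\Sigma_\ell$ as follows. Its nonterminals are the strings in $\{0,1\}^\ell$, and its start symbols are $0^{\ell-1}b$ for $b=0,1$. It contains the rule $q_0\to(r,u)(q_1,\dots,q_r)$ exactly when $P$ does not reject the word
$$P\,\#\,M\,\#\,1^n\,\#\,1^r\,\#\,u\,q_0\cdots q_r \tag{1}$$
within $2^n$ steps.

**Step 2: a system for this grammar.** We use the Cook–Levin tableau to build a system $S(P,M,n)$. Its bit vectors consist of the label bits $u$, the flag, the output, three $\ell$-bit strings $q_0,q_1,q_2$, and bits $c(t,p,\gamma)$. Here $0\le t\le2^n$ and $|p|\le2^{n+1}$. The symbol $\gamma$ ranges over the cell contents of $P$: a tape symbol, possibly together with a state. The head starts at position 0.

For each rank $r$ we take clauses expressing the following conditions.

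1. For $1\le i\le r$, the string $q_i$ at the node equals the string $q_0$ at its $i$-child, bit by bit.
2. If the flag is 1, then $q_0=0^{\ell-1}b$, where $b$ is the output.
3. The bit $c(0,p,\gamma)$ is 1 if cell $p$ initially contains $\gamma$ on input (1). The initial content of each cell depends on at most one bit of $u,q_0,\dots,q_r$.
4. $c(t,p-1,\gamma)\wedge c(t,p,\gamma')\wedge c(t,p+1,\gamma'')$ implies $c(t+1,p,\delta(\gamma,\gamma',\gamma''))$, whenever the indices are in range. Here $\delta$ is the local update rule of $P$.
5. The bit $c(t,p,\gamma)$ is 0 if $\gamma$ contains the rejecting state.

Each clause has at most four literals.

Conditions 3 and 4 force the bit of the actual cell content to be 1 whenever $|p|\le2^{n+1}-t$. This range includes the head position. So conditions 3–5 cannot be met if $P$ rejects (1) within $2^n$ steps. If it does not, the actual computation meets them.

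Consequently the strings $q_0$ of any solution form a derivation in $\mathcal R(P,M,n)$. Conversely, every derivation from $0^{\ell-1}b$ extends to a solution with flag 1 and output $b$ at the root and flag 0 elsewhere. Thus $L_b(S(P,M,n))$ is the language of the start symbol $0^{\ell-1}b$.

We have $d=2^{O(n)}$, so clauses can be coded by strings of a fixed length $O(n)$. These constants, and all bounds below, are independent of $P$ and $M$. Index the clause list by all strings of that length. At a string that codes one of the clauses above, put that clause. At every other string, put a tautology. Then $s=2^{O(n)}$, and the clause at a given index can be computed from $P,M,n$ in time polynomial in $n$. This requires only arithmetic and a lookup in the table of $P$. It does not require running $P$.

**Step 3: the fixed point.** By (E1), the symbols of $\mathcal G(S(P,M,n+1))$ have names of $O(n)$ bits. For all $n$ at least some absolute constant $n_1$, we can therefore pad and rename them so that the letters lie in $\Sigma_{n^2}$, the nonterminals lie in $\{0,1\}^{n^2}$, and the start symbols are $0^{n^2-1}b$.

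Let $F$ be a fixed machine that behaves as follows on inputs (1) with $n\ge\max(n_1,|P|+|M|)$:

> If $M$ halts on the empty input within $n$ steps, reject. Otherwise, accept if $q_0\to(r,u)(q_1,\dots,q_r)$ is a rule of $\mathcal G(S(P,M,n+1))$, and reject if it is not.

The definition is not circular, since $P$ is part of the input. By (E2) and Step 2, $F$ can be chosen to run in time polynomial in $n$ on these inputs. So there is an absolute constant $n_2\ge n_1$ such that $F$ finishes within $2^n$ steps whenever $n\ge n_2$.

Now take $P=F$. Put $n_0=\max(n_2,|F|+|M|)$, and put $S_n=S(F,M,n)$ for $n\ge n_0$. By construction:

- if $M$ halts within $n$ steps, then $L_0(S_n)=L_1(S_n)=\emptyset$;
- otherwise, $(L_0(S_n),L_1(S_n))$ is the pair of languages of $\mathcal G(S_{n+1})$.

**Step 4: the two cases.** Suppose $M$ halts. Then $S_n$ is trivially separable for all large $n$. By Proposition 9 and downward induction on $n$, the system $S_{n_0}$ is separable.

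Suppose $M$ does not halt. By Proposition 9, every $S_n$ is 0-confused. Moreover, if every $S_n$ is $k$-confused, then every $S_n$ is $(k+1)$-confused. So $S_{n_0}$ is $k$-confused for all $k$.

Take $S_M=S_{n_0}$, which is computable from $M$. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** Let $L_M$ be the set of trees in $H_1(S_M)$. It is effectively definable in monadic second-order logic, so an automaton for it can be computed.

If $M$ halts, then $L_M$ is CTL-definable by Proposition 10 and Lemma 5.

If $M$ does not halt, then by Proposition 10 and Lemma 6 the disjoint sets $H_0(S_M)$ and $H_1(S_M)$ are $k$-confused for every $k$. So no cascade determines membership in $L_M$. By Lemma 4, $L_M$ is not definable in CL+MOD. ∎

**Proof of Corollary 2.**

(a) The problems are in $\Sigma^0_1$: enumerate sentences, convert them to automata, and test equivalence. Theorem 1 gives hardness over $\Gamma=\{a_1,\dots,a_{12}\}$.

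Now let $f$ be a binary letter and $c$ a constant. If $f$ has larger rank, fill its other arguments with $c$. Put $\kappa_1=f(c,c)$ and $\kappa_{i+1}=f(\kappa_i,c)$, and define
$$\eta(a_i(t_1,\dots,t_r))=f\big(c,f(\kappa_i,f(t'_1,t'_2))\big),$$
where $t'_j=\eta(t_j)$ for $j\le r$ and $t'_j=f(c,c)$ otherwise. The map $\eta$ is injective, and $\eta(L_M)$ is effectively regular.

The nodes of $t$ correspond exactly to the nodes of $\eta(t)$ whose first child is a leaf and whose second child is not. Their labels and child relations can be read from bounded neighbourhoods, and the descendant order is preserved. Hence the image of $\eta$ is FO-definable and $t$ is FO-interpretable in $\eta(t)$. So $\eta(L_M)$ is FO-definable if $M$ halts.

If $\eta(L_M)$ is definable in CL+MOD, then Lemmas 4 and 3(b) give a cascade that determines membership in $L_M$. This is impossible when $M$ does not halt.

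(b) Ésik and Weil [10] prove that a regular tree language is FO-definable exactly when its syntactic preclone lies in this pseudovariety. The syntactic preclone is the preclone of the minimal automaton, and that automaton is computable. Apply Theorem 1.

(c) View a multitree as an unranked tree over $\Gamma\times\{1,2\}$. The second component gives the direction of the incoming edge and is ignored at the root. Being a multitree is a property in standard CTL, and $\langle i\rangle\varphi$ becomes $\mathsf{EX}(\text{direction }i\wedge\varphi)$.

Thus $H_1(S_M)$ is an effectively regular language of unranked trees. If $M$ halts, Lemma 5 shows that it is definable in CTL, and hence in all the listed logics. Conversely, on binary trees each listed logic translates into chain logic, since a path and a run of a word automaton along it can be coded by finitely many chains. A definition of $H_1(S_M)$ in any of them would therefore give a chain logic definition of $L_M$.

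(d) Consider Kripke structures labelled as in (c). Cut the unravelling below every node whose letter has rank 0. On finite structures, the property "the cut unravelling is finite and belongs to $H_1(S_M)$" is expressed by a μ-calculus formula $\mu_M$ computable from $M$. Indeed, finiteness says that every path reaches a letter of rank 0, the map $\mathrm{val}$ is a least fixed point, and the remaining conditions are CTL conditions on the labels and $\mathrm{val}$.

If $M$ halts, Lemma 5 gives a standard CTL formula that agrees with $\mu_M$ on finite structures: stop all modalities at letters of rank 0, and add that every path reaches such a letter. By the finite model property of the μ-calculus [19], the two formulas agree on all structures.

Conversely, suppose $\mu_M$ is equivalent to a CTL\* formula. Evaluate that formula on $\Gamma$-trees with loops added at the leaves. Each infinite path is then determined by a finite branch, so the formula translates into chain logic as in (c). This defines $L_M$, and hence $M$ halts. ∎

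## References

1. M. Benedikt, L. Segoufin. Regular tree languages definable in FO and in FO_mod. *ACM Trans. Comput. Logic* 11 (2009).
2. A. Blumensath. Some remarks on first-order definable tree languages. arXiv:2407.01169, 2024.
3. M. Bojańczyk. *Decidable Properties of Tree Languages*. PhD thesis, University of Warsaw, 2004.
4. M. Bojańczyk. It is undecidable if two regular tree languages can be separated by a deterministic tree-walking automaton. arXiv:1703.04997, 2017.
5. M. Bojańczyk, H. Michalewski. Some connections between universal algebra and logics for trees. arXiv:1703.04736, 2017.
6. M. Bojańczyk, L. Segoufin. Tree languages defined in first-order logic with one quantifier alternation. arXiv:1009.2854, 2010.
7. M. Bojańczyk, L. Segoufin, H. Straubing. Piecewise testable tree languages. *LICS 2008*, 442–451.
8. M. Bojańczyk, H. Straubing, I. Walukiewicz. Wreath products of forest algebras, with applications to tree logics. *Log. Methods Comput. Sci.* 8(3) (2012).
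9. B. Durand, A. Romashchenko, A. Shen. Fixed-point tile sets and their applications. *J. Comput. System Sci.* 78 (2012).
10. Z. Ésik, P. Weil. Algebraic characterization of logically defined tree languages. *Internat. J. Algebra Comput.* 20 (2010), 195–239.
11. U. Heuter. First-order properties of trees, star-free expressions, and aperiodicity. *Theoret. Informatics Appl.* 25 (1991), 125–146.
12. Z. Ji, A. Natarajan, T. Vidick, J. Wright, H. Yuen. MIP\* = RE. arXiv:2001.04383, 2020.
13. A. Marks, S. S. Nezhadi, H. Yuen. The recursive compression method for proving undecidability results. Manuscript. See also A. Marks, *A remark on compression*, SLMath lecture, 2023.
14. T. Place, L. Segoufin. Deciding definability in FO²(<h,<v) on trees. arXiv:1505.04934, 2015.
15. T. Place, M. Zeitoun. The covering problem. *Log. Methods Comput. Sci.* 14(3) (2018).
16. A. Potthoff. First-order logic on finite trees. *TAPSOFT 1995*, LNCS 915, 125–139.
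17. W. Thomas. Logical aspects in the study of tree languages. *CAAP 1984*.
18. *Automaton-based characterisations of first order logic over infinite trees*. arXiv:2604.26364, 2026.
19. D. Kozen. A finite model theorem for the propositional μ-calculus. *Studia Logica* 47 (1988).
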